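\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vv}{\mathrm{virt}}
\newcommand{\td}{\mathrm{td}}
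\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\Spec}{Spec}

\title{Virtual push-forwards to minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f:X\to Z$ and $g:Y\to Z$ be morphisms of complex projective varieties, where $X$ and $Y$ are smooth and birational over $Z$ and $K_Y$ is nef over $Z$. Although there need be no morphism from $X$ to $Y$, we show that $Rg_*\Q$ is a direct summand of $Rf_*\Q$, and that the Hodge structure $H^n(Y)$ is a direct summand of $H^n(X)$ for every $n$. In particular a smooth minimal model minimises every Hodge number in its birational class. The proof studies push-forwards of virtual structure sheaves on a birational cobordism at roots of unity.
\end{abstract}

\tableofcontents

\section{Introduction}

If $\varphi:X\to Y$ is a birational morphism of smooth projective varieties, then $\varphi_*[X]=[Y]$, and the projection formula makes $H^n(Y)$ a direct summand of $H^n(X)$. Manolache \cite{Ma} found conditions under which virtual classes push forward in the same way as fundamental classes. She used them to compare the Gromov--Witten theories of the total space and the base of a smooth fibration; certain blow-ups had been treated by Lai \cite{La}. These comparisons start from a morphism. The map from a variety to its minimal model is usually not a morphism, and it induces no map between moduli spaces of stable maps.

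In this article we show that the cohomology of a smooth minimal model behaves as if a push-forward of degree one existed.

\begin{maintheorem}
Let $f:X\to Z$ and $g:Y\to Z$ be morphisms of complex projective varieties. Suppose that $X$ and $Y$ are smooth and birational over $Z$, and that $K_Y\cdot C\geq0$ for every curve $C$ contracted by $g$. Then:
\begin{enumerate}
\item[(i)] for every $n$, the rational Hodge structure $H^n(Y)$ is isomorphic to a direct summand of $H^n(X)$;
\item[(ii)] the complex $Rg_*\Q_Y$ is isomorphic to a direct summand of $Rf_*\Q_X$.
\end{enumerate}
\end{maintheorem}

Taking $Z$ to be a point, we obtain $h^{a,b}(Y)\leq h^{a,b}(X)$ for all $a,b$ whenever $K_Y$ is nef. Part (ii) gives $b_n(Y_z)\leq b_n(X_z)$ for every fibre. It applies to crepant resolutions, to flips between smooth varieties and to smooth relatively minimal models of fibrations. The minimal model program from $X$ to $Y$ is allowed to pass through arbitrarily singular varieties.

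For the proof we realise $X$ and $Y$ as the two ends of a variety $W$ with a $\C^*$-action. The equivariant quantum $K$-ring of $W$ has a local factor defined over a quadratic extension of the ground ring. Expanded along one branch of this extension, the factor is the quantum cohomology of $Y$. Expanded along the other, it lies in the quantum cohomology of $X$. This compares the two cohomologies but loses the grading. We recover the grading from the Adams operation $\Psi^p$, which acts on $H^{2j}$ by $p^j$. At a $p$-th root of unity $\Psi^p$ has a quantum deformation. We prove that, when $K_Y$ is nef, this deformation is still almost divisible by $p^j$ on classes of degree $j$ (Proposition \ref{estimate}). Divisibility then passes from one branch to the other (Proposition \ref{transversal}).

When $K_X$ and $K_Y$ are both nef, the equality of Betti numbers is due to Batyrev \cite{Ba} and Wang \cite{Wa}, and the equality of Hodge numbers follows from the motivic integration of Kontsevich and Denef--Loeser \cite{DL}. The question whether minimal models also minimise cohomology goes back to \cite{Wa}. The conjectures of Bondal--Orlov \cite{BO} and Kawamata \cite{Ka} on derived categories would give an inequality for the sums $\sum_{a-b=i}h^{a,b}$. Iritani's blow-up formula \cite{Ir} and the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} likewise compare birational varieties only after Tate twists are forgotten. The idea of following one factor of a quantum ring through a birational map comes from these two papers.

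Birational cobordisms are due to Morelli and W{\l}odarczyk \cite{Wl}. Quantum $K$-theory at roots of unity and quantum Adams operations were studied for quasimaps by Koroteev--Smirnov \cite{KS} and Bai--Lee \cite{BL}. Their cohomological analogues were used by Chen \cite{Ch} and Pomerleano--Seidel \cite{PS} to constrain quantum connections. Our main external input is the Riemann--Roch theorem of Givental--Tonita \cite{GT} and Givental \cite{G3}.

\section{Background}

\paragraph{Notation and conventions.}
We work over $\C$, and cohomology has rational coefficients. For a smooth projective $V$ we put
$$\HH(V)=\bigoplus_iH^{2i}(V),\qquad \HH^{\geq j}(V)=\bigoplus_{i\geq j}H^{2i}(V).$$
An operator \emph{raises degree by at least $s$} if it maps each $H^{2i}$ into $\HH^{\geq i+s}$.

In Sections 2 and 3, $W$ is a smooth projective variety with an action of $T=\C^*$, an invariant morphism $W\to Z$ and an equivariant ample line bundle $\OO(1)$. We write $\Lambda$ for the standard character of $T$, and
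$$k=\Q(\Lambda)\subset\KK=\C((\Lambda-1)).$$
Let $K=K^0_T(W)\otimes\Q$ be the equivariant topological $K$-theory. It is a free $\Q[\Lambda^{\pm1}]$-module by the Bia{\l}ynicki-Birula decomposition. Localization and the Chern character identify $K_k$ with $\bigoplus_F\HH(F)\otimes k$, where $F$ runs over the fixed components.

The Adams operation $\Psi^m$ multiplies $H^{2i}(F)$ by $m^i$. It raises $\Lambda$, and the formal variables $Q$ and $x$ used below, to the $m$-th power. For an operator $B$ we define the linear operator $\Psi^m(B)$ by $\Psi^m(B)\Psi^m(v)=\Psi^m(Bv)$.

\begin{convention}
We count only curves contracted by the morphism to $Z$, and give a class $\beta$ the weight $Q^{\deg\beta}$. If a sum of effective classes is contracted, so is each summand. Hence this is a specialization of the Novikov variables, and it commutes with Adams operations.
\end{convention}

\subsection{Twisted Gromov--Witten theory}

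For a smooth projective $V$, with dual bases $\{a_i\}$ and $\{a^i\}$ of $\HH(V)$, put
$$S^V_\tau(a)=a+\sum_{\beta,n,i}\frac{Q^\beta}{n!}\Big\langle a,\tau,\dots,\tau,\frac{a_i}{-z-\psi}\Big\rangle_{0,n+2,\beta}a^i .$$
Let $*_\tau$ be the big quantum product. For $a\in\HH(V)$ and $D\in H^2(V)$ we have
\begin{equation}\label{qde}
-z\partial_aS^V_\tau=S^V_\tau\circ(a*_\tau),\qquad
S^V_{\tau+sD}=e^{-sD/z}\,S^V_\tau\big|_{Q^\beta\mapsto e^{sD\cdot\beta}Q^\beta}.
\end{equation}
The tangent spaces to Givental's Lagrangian cone are the modules $S^V_\tau\,\HH(V)[[z]]$; see \cite{G2}. The same holds for equivariant theories and for theories twisted by multiplicative characteristic classes.

\begin{theorem}[Coates--Givental \cite{CG}]\label{qrr}
Twist the theory of $V$ by invertible multiplicative classes of vector bundles, with coefficients in $\KK$. After the $Q^\beta$ are rescaled by a character of $H_2(V,\Z)$, the twisted cone is obtained from the untwisted one by multiplication by a class
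$$\Delta=\exp\Big(\sum_{m\geq-1}\delta_mz^m\Big),$$
where $\delta_m\in\HH(V)\otimes\KK$, $\delta_{-1}\in\HH^{\geq2}(V)\otimes\KK$ and $\delta_0\in\HH^{\geq1}(V)\otimes\KK$.
\end{theorem}

The rescaling absorbs the constant terms of the multiplicative classes. Each invariant depends polynomially on their other coefficients, so these need not be formal variables.

Let $S^{\td}_\tau$ be the operator of the equivariant theory of $W$ twisted by the Todd class of $T_W$. Let $S^{F,\mathrm{tw}}_\tau$ be the operator of the theory of a fixed component $F$, twisted by the Todd class of $T_W|_F$ and the inverse Euler class of $N_{F/W}$. The next result is Givental's localization argument; see \cite{Br}, \cite{FL} and \cite[Section 4]{Ir}.

\begin{theorem}\label{loc}
Let $\tau\equiv0$ modulo the formal variables, and expand the coefficients of $S^{\td}_\tau$ in $\KK((z))$. Then
$$S^{\td}_\tau=\Big(\bigoplus_FS^{F,\mathrm{tw}}_{\sigma_F}\Big)R$$
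for some classes $\sigma_F\equiv0$ and an operator $R\equiv1$ regular at $z=0$.
\end{theorem}

Let us recall why. Apply virtual localization to the $J$-function and restrict it to $F$. If the distinguished marking lies on a component which does not map into $F$, the contribution is a power series in $z$. Otherwise, take the maximal connected subcurve which contains the marking and maps into $F$. The branches attached to it contribute that same power series as a descendant input. So the restriction lies on the twisted cone of $F$, and differentiating in $\tau$ gives the theorem.

\subsection{Quantum $K$-theory}

Fix $\phi\in K$. Let $L_1$ be the cotangent line at the first marking of $\overline M_{0,n+2}(W,\beta)$, and let $\mathfrak S_n$ permute the last $n$ markings. The permutation-equivariant fundamental solution with input $x\phi$ is
$$S_x(v)=v+\sum_{\beta,n}Q^{\deg\beta}x^n\,
\Big((ev_1)_*\frac{\OO^{\vv}\otimes ev_2^*v\otimes\bigotimes_{i=3}^{n+2}ev_i^*\phi}{1-qL_1}\Big)^{\mathfrak S_n}.$$
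We write $S=S_0$, which does not depend on $\phi$. We use two standard facts; see \cite{G1}, \cite{Le}, \cite{G3}.
\begin{enumerate}
\item[(K1)] Each coefficient of $S_x$ becomes a Laurent polynomial in $q$ and $\Lambda$ after multiplication by a product of factors $1-q^a\Lambda^b$ with $a\geq1$. For $x=0$ these numerators preserve the image of the integral group $K^0_T(W)$, since they are given by push-forwards of coherent sheaves to $W\times W$.
\item[(K2)] The small quantum $K$-product $\star$ makes $A=K[[Q]]$ a commutative algebra over $\Q[\Lambda^{\pm1}][[Q]]$, and
$$(1-q)\,\partial_xS_x|_{x=0}=S\circ(\phi\star).$$
\end{enumerate}
Idempotents lift modulo $Q$. Thus the algebra $K_k[[Q]]$ is a product $\prod_FA_F$, with $A_F/QA_F=\HH(F)\otimes k$.

\subsection{Expansions at roots of unity}

Near $q=1$ we use the coordinate $z=\log q$. Near a primitive $m$-th root of unity $\zeta$, with $m>1$, we use $\epsilon=\log q^m$. We let $\Psi^m$ act on Laurent series in $z$ by $z\mapsto m\epsilon$. Put
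\begin{equation}\label{defh}
h(w,q)=\frac{\prod_{i=1}^m(1-wq^i)}{1-w^mq^{m^2}}=\prod_{i=1}^{m-1}\frac{1-wq^i}{1-wq^m\zeta^i},
\end{equation}
so that $h(w,\zeta)=1$. Let $\nu(w)$ be the Euler--Maclaurin expansion at $q=\zeta$ of
$$\prod_{r\geq1}\frac{1-w^mq^{m^2r}}{1-wq^r},$$
normalised by $\nu(1)=1$. It satisfies $\nu(wq^m)=h(w,q)\nu(w)$. Explicitly, with $\partial=w\partial_w$ and $u/(e^u-1)=\sum b_nu^n$,
\begin{equation}\label{defnu}
\partial\log\nu=\sum_{n\geq0}b_n\,\epsilon^{n-1}\,\partial^n\log h .
\end{equation}
Let $\nabla_\zeta=\prod\nu(w_i)$, where the $w_i$ are the $K$-theoretic Chern roots of $T^*_W$. It is an invertible power series in $\epsilon$.

\begin{theorem}[Givental--Tonita \cite{GT}, Givental \cite{G3}]\label{adelic}
Expand all coefficients in powers of $\Lambda-1$.
\begin{enumerate}
\item[(i)] Near $q=1$, under the Chern character, $S_x=S^{\td}_{\tau}R$. Here $\tau\equiv0$ and $R\equiv1$ modulo $(Q,x)$, and $R$ is regular at $z=0$.
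\item[(ii)] Near a primitive $m$-th root of unity $\zeta\neq1$,
$$S_x=\nabla_\zeta\,\Psi^m(S_x)\,G_\zeta(x),$$
where $G_\zeta(x)$ is regular and invertible at $\epsilon=0$, and $\Psi^m$ is applied to the expansion of $S_x$ at $q=1$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{translation}
This is the operator form of the adelic characterization. That theorem says that the expansion at $q=1$ of a value $J$ of the $J$-function lies on the cone of fake quantum $K$-theory, which is the Todd-twisted cone. It also says that the expansion of $J$ at $\zeta$ lies in the span of $\nabla_\zeta\Psi^m(\mathcal T)$, where $\mathcal T$ is the tangent space to that cone at $J$.

Apply this to the input $x\phi+\varepsilon v$, where $\varepsilon^2=0$ and $\Psi^m\varepsilon=0$ for $m>1$. The coefficient of $\varepsilon$ is $S_x(v)$, so the columns of $S_x$ lie in $\mathcal T$ and in the span of $\nabla_\zeta\Psi^m(\mathcal T)$. They form a basis of each, because $S_x\equiv1$ modulo $(Q,x)$. The equivariant statement follows by considering fibre classes in the $W$-bundles $W\times^T(\C^{n+1}\setminus0)\to\pp^n$. Multiplying $\nu$ by a power of $(1-w^m)/(1-w)$, as a different normalisation might, affects nothing below.
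\end{remark}

The coefficients of both sides of these identities lie in the fraction field of $\C[[\Lambda-1,z]]$, respectively of $\C[[\Lambda-1,\epsilon]]$. Therefore the identities also hold after expansion in $\KK((z))$, respectively in $\KK((\epsilon))$.

\section{Quantum Adams operations and nef fixed components}

Let $p$ be an odd prime and $\zeta$ a primitive $p$-th root of unity. Put $G=G_\zeta(0)$.

\begin{definition}
The \emph{quantum Adams operation} of $\alpha\in K_k[[Q]]$ is the operator
$$\theta(\alpha)=\big(G^{-1}\,\Psi^p(\alpha\star)\,G\big)\big|_{q=\zeta}.$$
\end{definition}

It is additive in $\alpha$, and $\theta(u\alpha)=\Psi^p(u)\theta(\alpha)$ for $u\in k[[Q]]$. Modulo $Q$, the operator $G$ is multiplication by $\nabla_\zeta^{-1}$. Hence $\theta(\alpha)$ is multiplication by $\Psi^p(\alpha)$ modulo $Q$.

\begin{lemma}\label{polynomial}
For $\phi\in K$, the operator $\theta(\phi)$ is an endomorphism of $(K\otimes\Q(\zeta))[[Q]]$. That is, its coefficients are Laurent polynomials in $\Lambda$.
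\end{lemma}

\begin{proof}
Consider $E=S_x^{-1}S_{qx}$. By Theorem \ref{adelic}(i) and the first equation in (\ref{qde}), the operator $zx\partial_x$ preserves the module spanned over power series in $z$ by the columns of $S_x$. So does $\exp(czx\partial_x)$ for any $c\in\Q$, the exponential converging in the $(z,x)$-adic topology. Taking $c=1$ shows that $E$ is regular at $(q,\Lambda)=(1,1)$.

Let $\zeta'$ be a primitive $m$-th root of unity. The operator $\Psi^m(S_x)$ is a series in $x^m$, and the substitution $x\mapsto qx$ multiplies $x^m$ by $e^\epsilon=\Psi^m(e^{z/m})$. Theorem \ref{adelic}(ii) and the case $c=1/m$ show that $E$ is regular at $(\zeta',1)$.

By (K1), the coefficients of $E$ can have poles only along components of the curves $q^a\Lambda^b=1$ with $a\geq1$. Each such component passes through a point $(\zeta',1)$, with $\zeta'$ a root of unity. Hence the coefficients of $E$ are Laurent polynomials. The same then holds for
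$$E^{(p)}=S_x^{-1}S_{q^px}=E(x)E(qx)\cdots E(q^{p-1}x).$$

By Theorem \ref{adelic}(ii) we have $E^{(p)}=G_\zeta(x)^{-1}\Psi^p(E)\,G_\zeta(q^px)$. By (K2) we have $E=1-x\,(\phi\star)+O(x^2)$. Setting $q=\zeta$ gives
$$E^{(p)}|_{q=\zeta}=1-x^p\,\theta(\phi)+O(x^{p+1}),$$
which proves the lemma.
\end{proof}

For the rest of this section, $Y\subset W$ is a fixed divisor of dimension $d$, with normal weight $\pm1$, such that $K_Y$ is nef over $Z$.

\subsection{The factor attached to $Y$}

Theorems \ref{adelic}(i), \ref{loc} and \ref{qrr} together give, over $\KK((z))$,
\begin{equation}\label{blocks}
S_x=\Big(\bigoplus_F\Delta_F\,S^F_{\tau_F}\Big)R .
\end{equation}
Here $R$ is regular and invertible at $z=0$, and is a multiplication operator modulo $(Q,x)$. The Novikov variables of $F$ are rescaled as in Theorem \ref{qrr}, and $\tau_F\in\HH^{\geq2}(F)\otimes\KK$ modulo $(Q,x)$.

Differentiate (\ref{blocks}) in $x$ and use (K2) and (\ref{qde}). At $x=z=0$ we get
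$$\phi\star=R^{-1}\Big(\bigoplus_F(\partial_x\tau_F)*_{\tau_F}\Big)R .$$
From now on $x=0$. Conjugation by $R|_{z=0}$ defines algebra homomorphisms
\begin{equation}\label{iso}
A_F\otimes_{k[[Q]]}\KK[[Q]]\longrightarrow\big(\HH(F)\otimes\KK[[Q]],\,*_{\tau_F}\big).
\end{equation}
They are the identity modulo $Q$, so they are isomorphisms. We write $A_Y^{\geq j}\subset A_Y$ for the preimage of $\HH^{\geq j}(Y)\otimes\KK[[Q]]$.

We only count classes with $K_Y\cdot\beta\geq0$. By the dimension axiom, quantum multiplication by an element of $\HH^{\geq j}(Y)$ therefore raises degree by at least $j$. In particular $A_Y[Q^{-1}]$ is a local ring, with maximal ideal $A_Y^{\geq1}[Q^{-1}]$.

\begin{definition}
Let $\eta$ be a new variable. We denote by $\cF^j$ the space of series
$$B(\eta,z)=\sum_{r\in\Z,\ m\geq0}z^{-r}\eta^mB_{r,m},$$
where $B_{r,m}$ is an endomorphism of $\HH(Y)\otimes\KK[[Q]]$ which raises degree by at least $j+r+m$.
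\end{definition}

We have $\cF^i\cF^j\subset\cF^{i+j}$, and the elements of $\cF^0$ have a pole of order at most $d$ in $z$. We extend an operator $B$ on the summand $\HH(Y)$ by zero to the other fixed components, and put
$$\cS(B)=S^{-1}BS .$$
The matrix coefficients of the linear map $\cS$ lie in $k(q)[[Q]]$.

\begin{lemma}\label{lift}
\begin{enumerate}
\item[(i)] The coefficients of $\cS$ have poles of order at most $2d$ at $q=1$ and at every primitive $p$-th root of unity.
\item[(ii)] Let $\alpha\in A_Y^{\geq j}$ and $N\geq1$. There is $B\in\cF^j$ which is a polynomial in $z^{\pm1},\eta,Q$ with coefficients over $k$, such that, identically in a variable $c$,
\begin{equation}\label{lifteq}
\cS\big(e^{-cK_Y}B(e^{cz},z)\,e^{cK_Y}\big)\equiv(\alpha\star)+O(z)\pmod{Q^N}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The component of $\tau_Y$ in $H^0(Y)$ only multiplies $S^Y_{\tau_Y}$ by a scalar, which cancels in $\cS$. Let $\tau$ be the rest of $\tau_Y$, and put
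$$\Sigma(\eta)=\Delta_Y\,S^Y_\tau\big|_{Q^\beta\mapsto\eta^{K_Y\cdot\beta}Q^\beta}.$$
By the dimension axiom, the part of the coefficient of $z^{-r}$ in $S^Y_\tau$ which comes from curves of class $\beta$ raises degree by at least $r+K_Y\cdot\beta$. Since $K_Y\cdot\beta\geq0$, both $\Sigma(\eta)$ and its inverse lie in $\cF^0$.

By (\ref{blocks}), $\cS(B)=R^{-1}\Sigma(1)^{-1}B\,\Sigma(1)R$. This proves (i) at $q=1$. Theorem \ref{adelic}(ii) gives
\begin{equation}\label{atzeta}
\cS(B)=G^{-1}\,\Psi^p(S)^{-1}\,\nabla_\zeta^{-1}B\,\nabla_\zeta\,\Psi^p(S)\,G ,
\end{equation}
and the same bound at $\zeta$ follows.

For (ii), let $a$ be the image of $\alpha$ under (\ref{iso}), and consider
$$B=\Sigma(\eta)\,(a*_\tau)\,\Sigma(\eta)^{-1}\in\cF^j .$$
By the two equations (\ref{qde}),
$$e^{-cK_Y}\Sigma(e^{cz})=\Delta_YS^Y_{\tau+czK_Y}=\Sigma(1)\,U,\qquad U=\exp(-c\,K_Y*_\tau)+O(z).$$
Each coefficient of $U$ in $z$ is a polynomial in $c$, because $K_Y*_\tau$ and its derivatives raise degree. Since $U$ commutes with $a*_\tau$ modulo $z$, this $B$ satisfies (\ref{lifteq}).

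By (i) we may discard the terms of $B$ divisible by $z^{2d+1}$ or by $Q^N$. Finitely many coefficients remain. Condition (\ref{lifteq}) is a system of linear equations for them, defined over $k$. It has a solution over $\KK$, and hence one over $k$.
\end{proof}

\subsection{A $p$-adic estimate}

Let $|\cdot|$ be the $p$-adic absolute value on $\Q(\zeta)$, extended to $k(\zeta)$ as the Gauss norm in $\Lambda$. Put $\pi=1-\zeta$, so that $|\pi|^{p-1}=|p|$. Norms of operators are taken in fixed rational homogeneous bases of the $\HH(F)$. Any given non-zero element of $k$ has norm $1$ for all large $p$.

Over the completion of $k(\zeta)$ consider the disc
$$\DD=\{\,|q-1|\leq|\pi|^{2/p}\,\}.$$
Let $\|\cdot\|$ be the supremum norm on $\DD$. It is multiplicative, and so extends to meromorphic functions. The disc contains all $p$-th roots of unity, and $\|q^p-1\|=|\pi|^2$. Thus $\epsilon=\log q^p$ is holomorphic on $\DD$, and is equal to $q^p-1$ times a unit of norm $1$.

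\begin{definition}
Suppose that we are given a meromorphic function $u$ on $\DD$ for each large prime $p$. We say that $u$ has \emph{size $s$} if there is an integer $C$, independent of $p$, such that $(q-1)^Cu$ is holomorphic and $\|u\|\leq|p|^s|\pi|^{-C}$.
\end{definition}

Sizes add under products. If $u$ has size $s$, the maximum principle applied to $(q-1)^Cu$ gives
\begin{equation}\label{maximum}
|u(\zeta)|\leq|p|^s|\pi|^{-2C}.
\end{equation}

Take $m=p$ in (\ref{defh}) and put $h_1=h(1,q)$. Each factor $1-q^p\zeta^i$ has constant absolute value $|\pi|$ on $\DD$. So $h_1$ is holomorphic and has size $-1$. The next lemma shows that $h_1$ accounts for the only large part of $\nabla_\zeta$.

\begin{lemma}\label{gamma}
Fix $M\geq1$. There is a class $\Gamma\in1+\HH^{\geq1}(Y)$, whose coefficients are functions of size $0$, such that at every primitive $p$-th root of unity $\zeta$
$$\nabla_\zeta|_Y\equiv a_\zeta\,\Gamma\,\exp\Big(\frac{\log h_1}{\epsilon}K_Y\Big)\pmod{\epsilon^M}$$
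for an invertible scalar series $a_\zeta$.
\end{lemma}

\begin{proof}
The Chern roots of $T^*_W|_Y$ have the form $w_0e^y$. For the roots of $T_Y^*$ we have $w_0=1$ and $\sum y=K_Y$. For the conormal bundle $w_0=\Lambda^{\pm1}$. Expand $\log\nu(w_0e^y)$ in powers of $y$ and use (\ref{defnu}). Modulo $\epsilon^M$, the part of $\log\nabla_\zeta|_Y$ of positive degree is a linear combination of the functions
$$u_{n,s}=\epsilon^{n-1}\,(\partial^s\log h)(w_0,q),\qquad 0\leq n\leq M,\quad n\leq s<n+d .$$
The coefficients are rational classes on $Y$ which do not depend on $p$ or $\zeta$. The terms with $w_0=1$ and $s=0$ add up to $K_Y\log h_1/\epsilon$. It is enough to show that all the other $u_{n,s}$ have size $0$, since we can then take $\Gamma$ to be the exponential of their contribution.

Let $s\geq1$. By (\ref{defh}), $(\partial^s\log h)(w_0,q)$ is a sum of terms $\pm P_s(w)/(1-w)^s$, where $P_s\in\Z[w]$, and $w=w_0q^i$ or $w=w_0q^p\zeta^i$ with $0<i<p$. In each case $\|1-w\|\geq|\pi|$, and the only possible zero of $1-w$ on $\DD$ is a simple zero at $q=1$. So the sum has size $0$. It vanishes at every primitive $p$-th root of unity, because $h(w,\zeta)=1$ for all $w$. Dividing by $\epsilon$ therefore creates no new pole away from $q=1$, and $u_{n,s}$ has size $0$.

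Let $s=0$ and $w_0=\Lambda^{\pm1}$. The function $h(w_0,q)-1$ is holomorphic and bounded by $1$ on the open disc $|q-1|<1$. It vanishes at the $p-1$ primitive $p$-th roots of unity. Hence
$$\|h(w_0,q)-1\|\leq|\pi|^{2(p-1)/p}<|\pi| .$$
So $\log h(w_0,q)$ is holomorphic on $\DD$, has norm at most $1$ and vanishes at these roots. Again $u_{0,0}$ has size $0$.
\end{proof}

\begin{proposition}\label{estimate}
Let $\alpha\in A_Y^{\geq j}$ and $N\geq1$. There is a constant $C$ such that, for all large primes $p$, the coefficients of $Q^n$ in $\theta(\alpha)$ with $n<Np$ have norm at most $|p|^j|\pi|^{-C}$.
\end{proposition}

\begin{proof}
We assume that $p\geq N$, and work modulo $Q^{Np}$.

\emph{Step 1.} We bound $\cS$ on $\DD$. By (K1), for large $p$ the coefficients of $\cS$ have Gauss norm at most $1$ as rational functions of $q$ and $\Lambda$. Here we use that the change from integral classes to our bases involves finitely many fixed elements of $k$.

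A factor $1-q^a\Lambda^b$ with $b\neq0$ has no zero in the disc $|q-1|<1$. So the only possible poles in this disc are roots of unity of order a power of $p$. If $m\geq p^2$, then $\Psi^m(S)\equiv1$ modulo $Q^{Np}$, and $S$ is regular at the primitive $m$-th roots of unity by Theorem \ref{adelic}(ii). By Lemma \ref{lift}(i), $(q^p-1)^{2d}\cS$ has no poles in $|q-1|<1$. It is therefore bounded by $1$ there. We conclude that $\|\cS\|\leq|\pi|^{-4d}$, and that the poles of $\cS$ on $\DD$ are $p$-th roots of unity and have order at most $2d$.

\emph{Step 2.} Choose $B$ as in Lemma \ref{lift}(ii). It does not depend on $p$. Put
$$B_p=\sum_{r,m}(p\epsilon)^{-r}\,h_1^m\,\Psi^p(B_{r,m}).$$
Since $B_{r,m}$ raises degree by at least $j+r+m$, the operator $\Psi^p(B_{r,m})$ has norm at most $|p|^{j+r+m}$. Also $\|h_1\|\leq|p|^{-1}$ and $r\leq d$. Hence $\|B_p\|\leq|p|^j|\pi|^{-2d}$. The poles of $B_p$ are $p$-th roots of unity and have order at most $d$.

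Choose $\Gamma$ as in Lemma \ref{gamma} with $M=3d+1$, and put
$$\Theta=\cS(\Gamma B_p\Gamma^{-1}).$$
Then $\|\Theta\|\leq|p|^j|\pi|^{-C}$, and $\Theta$ has a pole of order at most $C$ at $q=1$, with $C$ independent of $p$. Its only other possible poles on $\DD$ are the primitive $p$-th roots of unity.

\emph{Step 3.} Let $\zeta$ be any such root, and put $c=\log h_1/(p\epsilon)$. This is a power series in $\epsilon$, because $h_1(\zeta)=1$. By Lemma \ref{gamma},
$$\Gamma B_p\Gamma^{-1}=\nabla_\zeta\,e^{-pcK_Y}B_p\,e^{pcK_Y}\,\nabla_\zeta^{-1}+O(\epsilon^{2d+1}).$$
Apply $\Psi^p$ to (\ref{lifteq}), keeping the variable $c$ fixed, and then substitute our value of $c$. This turns $e^{cz}$ into $e^{cp\epsilon}=h_1$ and $e^{cK_Y}$ into $e^{pcK_Y}$. We get
$$\Psi^p(S)^{-1}\,e^{-pcK_Y}B_p\,e^{pcK_Y}\,\Psi^p(S)=\Psi^p(\alpha\star)+O(\epsilon).$$
Together with (\ref{atzeta}), this gives $\Theta=\theta(\alpha)+O(\epsilon)$ at $\zeta$.

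Thus $\Theta$ is regular at all primitive $p$-th roots of unity. So it has size $j$, and (\ref{maximum}) gives the required bound.
\end{proof}

\section{Virtual push-forwards along birational maps}

In this section $X$, $Y$ and $Z$ are as in the main theorem, and $d=\dim X$. We first place $X$ and $Y$ at the two ends of a cobordism.

\begin{construction}\label{cobordism}
Choose very ample effective divisors $H_X$ on $X$ and $H_Y$ on $Y$. Choose a common affine open subset $U$ of $X$ and $Y$ disjoint from both. Choose effective divisors $D_X$ and $D_Y$, with supports $X\setminus U$ and $Y\setminus U$, such that $H_X+D_X$ and $H_Y+D_Y$ are base point free. Let $t$ be the coordinate on $T$. The line bundles
$$N_X=\Spec_X\bigoplus_{i\geq0}t^i\OO(iD_X),\qquad N_Y=\Spec_Y\bigoplus_{i\geq0}t^{-i}\OO(iD_Y)$$
both contain $U\times T$. Consider the following space of functions on $U\times T$:
$$V=H^0(H_X)\oplus t\,H^0(H_X+D_X)\oplus t^{n-1}H^0(H_Y+D_Y)\oplus t^nH^0(H_Y).$$

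For large $n$, its elements extend to sections of the pull-back of $\OO(H_X)$ to $N_X$. The first two summands give a closed embedding of $N_X$ in the complement of a linear subspace of a projective space. Hence $V$ gives a closed embedding of $N_X$ in the open subset of $\pp(V^\vee)\times Z$ where the first summand does not vanish. The same argument applies to $N_Y$ and $t^{-n}V$.

Thus the closure of $U\times T$ in $\pp(V^\vee)\times Z$ contains $N_X$ and $N_Y$ as open subsets. Let $W$ be a projective equivariant resolution of this closure which is an isomorphism over the smooth locus. Then $X$ and $Y$ are fixed divisors of $W$ with normal weights $\pm1$, and $U\times\pp^1$ is an invariant open subset of $W$.
\end{construction}

Let $\ell=\{u\}\times\pp^1$ for a very general point $u\in U$, and let $e=\deg\ell$. With a suitable linearization of $P=\OO_\ell(-1)$, and after inverting the action if necessary, the equivariant quantum $K$-ring of $\ell$ is
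$$R'=R_0[P]\big/\big((1-P)(1-\Lambda P)-Q^e\big),\qquad R_0=\Q[\Lambda^{\pm1}][[Q]].$$

\begin{lemma}\label{character}
Restriction to $\ell$ is a homomorphism of $R_0$-algebras $\chi:A\to R'$.
\end{lemma}

\begin{proof}
A rational curve in $Y$ through the very general point $u$ is free, so it has negative intersection with $K_Y$. Hence no such curve is contracted by $g$. By projecting from $U\times\pp^1$ to $U$, we see that a rational curve in $W$ which meets $\ell$ and is contracted in $Z$ equals $\ell$. Therefore a genus zero stable map which we count, and whose image meets $\ell$, factors through $\ell$.

Since $U$ is affine, near these maps the moduli space is $U\times\overline M_{0,n+2}(\pp^1,b)$ for some degree $b$, and it is unobstructed. By base change, restriction to $\ell$ intertwines the operators $S_x$ of $W$ and of $\ell$. The lemma follows from (K2).
\end{proof}

By Hensel's lemma, the equation defining $R'$ has two roots in
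$$\Z[\Lambda^{\pm1},(\Lambda-1)^{-1}][[Q]].$$
Modulo $Q$ they are the restrictions of $P$ to the points $\ell\cap X$ and $\ell\cap Y$, and we call them $P_X$ and $P_Y$ accordingly. They define two expansions
$$\iota_X,\ \iota_Y:R'\to k[[Q]].$$
For $r\in R'$, let $\iota_X(r)_{n,m}$ be the coefficient of $Q^n(\Lambda-1)^m$ in the Laurent expansion of $\iota_X(r)$ at $\Lambda=1$. We define $\iota_Y(r)_{n,m}$ in the same way.

\begin{lemma}\label{functionals}
The ring $R'$ is a domain and both expansions are injective. Each functional $r\mapsto\iota_X(r)_{n,m}$ is a finite $\Q$-linear combination of the functionals $r\mapsto\iota_Y(r)_{n',m'}$.
\end{lemma}

\begin{proof}
Put $\lambda=\Lambda-1$ and $\widehat R=\Q[[\lambda,Q]]$. The discriminant of our quadratic equation is $\lambda^2+4\Lambda Q^e$. Suppose that it equals $\delta^2$, with $\delta$ in the fraction field of $\widehat R$. Then $\delta\in\widehat R$ and
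$$(\delta-\lambda)(\delta+\lambda)=4\Lambda Q^e .$$
By unique factorization, each factor is a unit times a power of $Q$. But one of them is $\pm2\lambda$ modulo $Q$, which is a contradiction. So the equation is irreducible, and both expansions extend to injective maps
$$\widehat R\oplus\widehat R\,P\to\Q((\lambda))[[Q]].$$
This proves the first statement.

All our functionals extend to $\widehat R\oplus\widehat R\,P$, and each depends on finitely many Taylor coefficients. Let $\mathcal V$ be the space of all functionals with this property. Its full dual is $\widehat R\oplus\widehat R\,P$. By injectivity, the span of the functionals $\iota_Y(\cdot)_{n',m'}$ has zero annihilator. Hence this span is all of $\mathcal V$.
\end{proof}

We use the same symbols $\iota_X$ and $\iota_Y$ for the induced maps $A\otimes_{R_0}R'\to K_k[[Q]]$. The next proposition says that passing from $Y$ to $X$ cannot lower degrees.

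\begin{proposition}\label{transversal}
Let $\alpha\in A\otimes_{R_0}R'$ be non-zero, with $\iota_Y(\alpha)\in A_Y^{\geq j}$ and $\iota_X(\alpha)\in A_X$. Then the leading coefficient of $\iota_X(\alpha)$ in $Q$ lies in $\HH^{\geq j}(X)\otimes k$.
\end{proposition}

\begin{proof}
Write $\iota_X(\alpha)=Q^n\phi+O(Q^{n+1})$, with $\phi\in\HH(X)\otimes k$. Suppose that the claim fails. Then there are $i<j$ and a linear form $\mu:H^{2i}(X)\to\Q$ such that $\mu(\phi)\in k$ is non-zero. We extend $\mu$ by zero to the other degrees and the other fixed components. Let $\kappa\neq0$ be the coefficient of some power $(\Lambda-1)^m$ in $\mu(\phi)$.

By Lemma \ref{functionals}, the functional $\iota_X(\cdot)_{n,m}$ is a rational combination of functionals $\iota_Y(\cdot)_{n',m'}$ with $n'<N$, for some $N$. None of these choices depends on $p$. So for large $p$ and all $r\in R'\otimes\Q(\zeta)$ we have
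\begin{equation}\label{compare}
|\iota_X(r)_{n,m}|\leq\max_{n'<N,\ m'}|\iota_Y(r)_{n',m'}| .
\end{equation}

Write $\alpha=\alpha_0+P\alpha_1$ with $\alpha_0,\alpha_1\in A$, and put $a_s=\mu(\theta(\alpha_s)1)$ for $s=0,1$. By Lemma \ref{polynomial}, $a_s\in R_0\otimes\Q(\zeta)$. For $F=X$ and $F=Y$ we have
$$\mu\big(\theta(\iota_F\alpha)1\big)=a_0+a_1\Psi^p(P_F).$$

Every $v\in k(\zeta)[[Q]]$ has a unique expression
$$v=\sum_{0\leq a,b<p}\Lambda^aQ^b\,v_{a,b}(\Lambda^p,Q^p).$$
Put $\Pi(v)=v_{0,0}$. Then $\Pi(v\Psi^p(w))=\Pi(v)w$ for $w\in k[[Q]]$. The coefficient of $Q^{n'}$ in $\Pi(v)$ has Gauss norm at most that of the coefficient of $Q^{pn'}$ in $v$. Consider
$$r=\Pi(a_0)+\Pi(a_1)P\in R'\otimes\Q(\zeta).$$
By construction $\iota_F(r)=\Pi\big(\mu(\theta(\iota_F\alpha)1)\big)$ for both choices of $F$.

On the side of $X$ we have $\theta(\iota_X\alpha)1=Q^{pn}\Psi^p(\phi)+O(Q^{pn+1})$. Hence
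$$\iota_X(r)=p^iQ^n\mu(\phi)+O(Q^{n+1}),\qquad\iota_X(r)_{n,m}=p^i\kappa .$$

On the side of $Y$, Proposition \ref{estimate} shows that the coefficients of $Q^{n'}$ in $\iota_Y(r)$ with $n'<N$ have Gauss norm at most $|p|^j|\pi|^{-C}$. They lie in $\Q(\zeta)[\Lambda^{\pm1},(\Lambda-1)^{-1}]$, so the same bound holds for all their Laurent coefficients at $\Lambda=1$.

For large $p$, inequality (\ref{compare}) now gives $|p|^i\leq|p|^j|\pi|^{-C}$. This means that $i\geq j-C/(p-1)$, which contradicts $i<j$ when $p$ is large.
\end{proof}

\begin{definition}
A \emph{symmetry group} of $W$ is a reductive group $\cG$ over $\Q$, not necessarily connected, which acts on $\bigoplus_F\HH(F)$ by graded algebra automorphisms. We require that it preserve the summands $\HH(X)$ and $\HH(Y)$, and that the induced action on $K_k[[Q]]$ fix the class of $\OO(1)$ and preserve $\star$.
\end{definition}

\begin{theorem}\label{even}
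Let $\cG$ be a symmetry group of $W$. For every $j$, the representation $H^{2j}(Y)$ of $\cG$ is isomorphic to a direct summand of $H^{2j}(X)$.
\end{theorem}

\begin{proof}
Let $D$ denote the restriction of $c_1(\OO(1))$ to $X$ or to $Y$. It is ample and $\cG$-invariant. By hard Lefschetz we may assume that $2j\geq d$.

Let $L$ be the fraction field of $R'$. It contains $k$, so $\cG$ acts on the $L$-algebra $A_L=A\otimes_{R_0}L$. The character $\chi:A_L\to L$ is $\cG$-invariant, because the restriction of a class to $\ell$ is determined by its components in $H^0(X)$ and $H^0(Y)$. Let $A_\chi$ be the local factor of $A_L$ at $\chi$. Put
$$\xi=[\OO(1)]-\chi([\OO(1)]),\qquad
I=\ker(\xi\star)\cap\im\big((\xi\star)^{2j-d}\big)\cap A_\chi .$$
Then $I$ is a representation of $\cG$ over $L$. We study it through the two embeddings $\iota_X,\iota_Y:L\to k((Q))$. We write $I_X$ and $I_Y$ for the corresponding extensions of scalars.

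\emph{Step 1.} Modulo $Q$, the character $\iota_Y\chi$ is restriction to a point of $Y$. So it factors through $A_Y$. Since $A_Y[Q^{-1}]$ is local, it is the extension of scalars of $A_\chi$ along $\iota_Y$.

Under (\ref{iso}), the element $\xi$ lies in $\HH^{\geq1}(Y)$, and modulo $Q$ it equals a power of $\Lambda$ times $e^D-1$. Thus $\xi\star$ raises degree by at least one. Its part of degree one satisfies hard Lefschetz, since it does so modulo $Q$. Hence the degree filtration is the monodromy filtration of $\xi\star$. It follows that, over $\KK((Q))$, the space $I_Y$ is the kernel of the surjection
$$\xi\star:\HH^{\geq j}(Y)\to\HH^{\geq j+1}(Y).$$
In particular $I_Y\subset A_Y^{\geq j}[Q^{-1}]$ and $\dim I_Y=b_{2j}(Y)$.

The reduction of the lattice $I_Y\cap A_Y$ modulo $Q$ is a subrepresentation of
$$\big(\ker D\cap\HH^{\geq j}(Y)\big)\otimes k\cong H^{2j}(Y)\otimes k$$
of full dimension. Representations of a reductive group do not deform, so $I\cong H^{2j}(Y)\otimes L$.

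\emph{Step 2.} In the same way $\iota_X\chi$ factors through $A_X$, so $I_X\subset A_X[Q^{-1}]$. Let $\overline I\subset\HH(X)\otimes k$ be the reduction of $I_X\cap A_X$ modulo $Q$. By Step 1, $\overline I\cong H^{2j}(Y)\otimes k$ as a representation. Modulo $Q$, the element $\xi$ acts on $\HH(X)$ as a power of $\Lambda$ times $e^D-1$. Hence $\overline I\subset\ker D$.

The field $\iota_X(L)$ contains $k(Q)$, so it is dense in $k((Q))$. Thus each non-zero element of $\overline I$ is the leading coefficient of $\iota_X(\alpha)$ for some $\alpha\in I$. Clearing denominators only multiplies this coefficient by an element of $k^\times$, so we may take $\alpha\in A\otimes_{R_0}R'$. By Step 1, $\iota_Y(\alpha)\in A_Y^{\geq j}$. Proposition \ref{transversal} now gives
$$\overline I\subset\big(\ker D\cap\HH^{\geq j}(X)\big)\otimes k\cong H^{2j}(X)\otimes k .$$
Multiplicities of representations can be compared after extension of scalars, and the theorem follows.
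\end{proof}

\section{Applications}

\subsection{Hodge structures}

\begin{theorem}\label{hodge}
In the situation of the main theorem, the Hodge structure $H^n(Y)$ is isomorphic to a direct summand of $H^n(X)$ for every $n$.
\end{theorem}

\begin{proof}
Let $\cG$ be the Hodge group of $\bigoplus_F\HH(F)$. It is reductive and fixes all Hodge tensors. The product $\star$ is determined by the push-forwards of virtual structure sheaves to $W^2$ and $W^3$. By localization, it is therefore determined by algebraic classes on products of fixed components, with coefficients in $k$. So $\cG$ is a symmetry group. A $\cG$-equivariant rational map between Hodge structures of the same weight is a morphism of Hodge structures. Hence Theorem \ref{even} proves the claim for even $n$.

Let $n$ be odd, and let $\cG_0$ be the Hodge group of $H^*(X)\oplus H^*(Y)$. Choose a very general elliptic curve $C$. The group $\cG_0$ has only countably many representations, so we may assume that $\mathrm{Sym}^2H^1(C)$ is not among them, even up to Tate twist. By Goursat's lemma, the Hodge group of $H^*(X)\oplus H^*(Y)\oplus H^1(C)$ is then $\cG_0\times SL_2$.

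Apply the even case to $X\times C$ and $Y\times C$ in degree $n+1$. The multiplicity spaces of the standard representation of $SL_2$ are $H^n(X)$ and $H^n(Y)$. This proves the claim for odd $n$.
\end{proof}

\subsection{Direct images}

\begin{theorem}\label{sheaf}
In the situation of the main theorem, $Rg_*\Q_Y$ is isomorphic to a direct summand of $Rf_*\Q_X$.
\end{theorem}

\begin{proof}
By the decomposition theorem \cite{BBD},
$$Rf_*\Q_X[d]\cong\bigoplus_i\cP^i_X[-i],\qquad Rg_*\Q_Y[d]\cong\bigoplus_i\cP^i_Y[-i],$$
with $\cP^i_X$ and $\cP^i_Y$ semisimple perverse sheaves. We fix $i$ and show that $\cP^i_Y$ is a summand of $\cP^i_X$. This may be checked with complex coefficients.

\emph{Step 1.} Replace $X$, $Y$ and $Z$ by their products with $\pp^2$ or $\pp^3$. This replaces each perverse sheaf by its shifted pull-back, and does not change multiplicities. We may thus assume that $d-1+i$ is even, and that $f(X)$ and the supports of all simple summands have dimension at least $2$.

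Embed $Z$ as a proper subvariety of a projective space, using the $m$-th power of a very ample line bundle. Let $B$ be a sufficiently small dense open subset of the dual projective space. For a semisimple perverse sheaf $\cP$ as above, the groups $H^0(H,\cP|_H[-1])$, for $H\in B$, form a semisimple local system on $B$. Let $\Van(\cP)$ be the sum of its non-constant simple summands.

By Brylinski \cite{Bry}, the Radon transform is an equivalence between the categories of perverse sheaves modulo constant ones on a projective space and on its dual. Hence, for simple $\cP$, the local system $\Van(\cP)$ is zero or simple, and it determines $\cP$ if it is non-zero.

For large $m$ it is non-zero for each of our finitely many simple summands. Indeed, the Euler characteristic of $\cP|_H$ is a polynomial in $m$ whose degree is the dimension of the support of $\cP$. By weak Lefschetz and the global invariant cycle theorem, the contributions to it other than $\Van(\cP)$ are bounded in terms of $H^*(Z,\cP)$.

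It is therefore enough to show that $\Van(\cP^i_Y)$ is a summand of $\Van(\cP^i_X)$.

\emph{Step 2.} For $H\in B$, the varieties $X_H=f^{-1}(H)$ and $Y_H=g^{-1}(H)$ are smooth, connected and birational over $Z$. By adjunction, $K_{Y_H}$ is nef over $Z$. We have
$$H^{d-1+i}(X_H)\cong\bigoplus_lH^{i-l}\big(H,\cP^l_X|_H[-1]\big).$$
By weak Lefschetz, the terms with $l\neq i$ are constant over $B$. So the non-constant part of this local system is $\Van(\cP^i_X)$. The same holds for $Y$.

Carry out Construction \ref{cobordism} for $X_H$ and $Y_H$ over the function field of $B$. After shrinking $B$ we obtain a smooth projective family of cobordisms. Let $\cG$ be the Zariski closure of the monodromy on the even cohomology of their fixed loci. It is reductive by Deligne's theorem \cite{De}. It preserves $\star$, because virtual structure sheaves are deformation invariant \cite{Le}. Thus it is a symmetry group.

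Theorem \ref{even} shows that the local system $H^{d-1+i}(Y_H)$ is a summand of $H^{d-1+i}(X_H)$. Taking non-constant parts finishes the proof.
\end{proof}

\subsection{Minimal models, crepant resolutions and flips}

\begin{corollary}
Let $Y$ be a smooth projective variety with nef canonical class. Then
$$h^{a,b}(Y)\leq h^{a,b}(X)$$
for all $a,b$ and all smooth projective varieties $X$ birational to $Y$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{hodge} with $Z$ a point.
\end{proof}

\begin{corollary}\label{fibres}
In the situation of the main theorem, for every $z\in Z$ and every $n$ we have
$$b_n(Y_z)\leq b_n(X_z).$$
In particular $\dim Y_z\leq\dim X_z$. If the dimensions are equal, then $Y_z$ has at most as many components of top dimension as $X_z$.
\end{corollary}

\begin{proof}
Take stalks in Theorem \ref{sheaf} and use proper base change. The last two statements follow by looking at the top non-zero cohomology of $Y_z$.
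\end{proof}

\begin{remark}
Theorems \ref{hodge} and \ref{sheaf} and Corollary \ref{fibres} apply in each of the following cases.
\begin{enumerate}
\item $Y\to Z$ is a projective crepant resolution, and $X\to Z$ is any projective resolution.
\item $X\to Z\leftarrow Y$ is a flip between smooth projective varieties.
\item $Y\to Z$ is a relatively minimal fibration with smooth total space, such as a degeneration over a curve, and $X\to Z$ is any other smooth projective model of it.
\end{enumerate}
\end{remark}

\begin{remark}
Our splittings come from a comparison of multiplicities in semisimple categories. We do not claim that they are canonical, or that they are induced by algebraic cycles. The smoothness of $Y$ is used in Construction \ref{cobordism} and throughout Section 3, and we make no statement about singular minimal models.
\end{remark}

\end{document}
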